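\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BT}{\mathbb T}\newcommand{\BZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}
\newcommand{\bD}{\mathbf D}\newcommand{\bE}{\mathbf E}\newcommand{\bG}{\mathbf G}\newcommand{\bu}{\mathbf u}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\U}{\mathrm U}
\newcommand{\Her}{\mathrm{Her}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\pr}{\mathrm{pr}}\newcommand{\ord}{\mathrm{ord}}
\newcommand{\corank}{\mathrm{corank}}\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\cris}{\mathrm{cris}}
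\newcommand{\dR}{\mathrm{dR}}\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\Log}{\mathrm{Log}}
\newcommand{\Hf}{H^1_{\mathrm f}}\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A rank zero $p$-converse without complex multiplication or self-duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a non-CM newform of weight two, $K$ an imaginary quadratic field and $\chi$ any Hecke character of $K$ of finite order. For every prime $p$ which splits in $K$ and at which $f$ is not supercuspidal, we prove
$$\Hf(K,V_f(1)\otimes\chi)=0\implies L(1,f_{/K}\otimes\chi)\neq0 .$$
Neither self-duality nor ordinarity is assumed, the residual representation is arbitrary, and $p=2$ is allowed. This gives a rank zero $p$-converse for $\BQ$-curves over $K$, and for weight two newforms with non-trivial nebentypus.
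\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\noindent Burungale and Tian \cite{BT} established the rank zero $p$-converse for elliptic curves over an imaginary quadratic field $K$ with complex multiplication by $K$, and more generally for CM newforms. These newforms need not be self-dual. The present article takes up the same question for weight two forms without complex multiplication, again with no self-duality.

\subsubsection{$p$-converse}
An elliptic curve over $K$ is a \emph{$\BQ$-curve} if it is isogenous over $\ov\BQ$ to its conjugate. The curves of \cite[Thm.~1.1]{BT} have rational $j$-invariant, so they are $\BQ$-curves. Here is the counterpart of that theorem for non-CM curves.

\begin{thm}\label{A}
Let $E$ be a non-CM $\BQ$-curve over an imaginary quadratic field $K$, and $p=\fp\ov\fp$ a prime split in $K$. Suppose that $E$ has semistable reduction over some abelian extension of $K_\fp$. Then
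$$\corank_{\BZ_p}\Sel_{p^\infty}(E_{/K})=0\implies\ord_{s=1}L(s,E_{/K})=0 .$$
\end{thm}

The local hypothesis is automatic if $p\equiv1\bmod 12$. It holds at every split prime, $2$ included, for the quadratic twist by any element of $K^\times$ of a semistable curve over $\BQ$.

For a newform $f$, let $V_f$ be the $p$-adic Galois representation with $L(s,V_f)=L(s,f)$, at any prime of the coefficient field above $p$. Theorem \ref{A} is a special case of our main result.

\begin{thm}\label{B}
Let $f\in S_2(\Gamma_1(N))$ be a non-CM newform, $K$ an imaginary quadratic field and $\chi$ a Hecke character of $K$ of finite order. Let $p$ be a prime which splits in $K$ and at which $f$ is not supercuspidal. Then
$$\Hf(K,V_f(1)\otimes\chi)=0\implies L(1,f_{/K}\otimes\chi)\neq0 .$$
\end{thm}

The condition on $f$ holds whenever $p^2\nmid N$. There is no condition on the conductor of $\chi$.

\subsubsection{Dirichlet twists} For newforms over $\BQ$ the field $K$ is at our disposal.

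\begin{cor}\label{C}
Let $f$ be a newform of weight two with non-trivial nebentypus, and $p$ a prime at which $f$ is not supercuspidal. Then
$$\Hf(\BQ,V_f(1))=0\iff L(1,f)\neq0 .$$
In particular this holds at every prime $p$ for the twist of a semistable elliptic curve over $\BQ$ by a Dirichlet character of order at least three.
\end{cor}

Much more is known under self-duality. OpenAI \cite{OA} has announced the $p$-converse in ranks zero and one for all elliptic curves over $\BQ$ and all $p$, which covers twists by quadratic Dirichlet characters. See also \cite{BT2} for $p=2$, and \cite{FW} for self-dual Hecke characters in rank one. The main conjectures of \cite{SU2}, \cite{CLW}, \cite{X} yield rank zero converses under hypotheses on $p$ and on the residual representation.

Without self-duality, the closest result known to us is due to Wan \cite{W}. It applies to general unitary groups, but it concerns ordinary forms, and its condition on the Hodge--Tate weights excludes weight two.

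\begin{remark}
One expects the $p$-converse for every newform of even weight at every prime, and we fall short of this. Supercuspidal primes, primes non-split in $K$ and higher weights are not treated. The first restriction is inherent in the method, which needs finite slope. Thus Theorem \ref{B} complements \cite{BT} and does not contain it.
\end{remark}

\subsubsection{About the proofs}
Elliptic units are no longer available, so we use Eisenstein congruences in the manner of Ribet \cite{Ri1}. The Klingen Eisenstein series on $\U(2,2)$, its construction by pullback and the shape of its Fourier coefficients are those of Skinner--Urban \cite{SU2}. The use of finite slope deformations follows Bella\"iche--Chenevier \cite{BC1} and \cite{SU1}.

We attach Klingen series $\bG_i$ to members of a Coleman family through $f$, of weights $2+t_i$ with $t_i\to0$ $p$-adically. For an integer $s$ which counts certain vanishing Euler factors, we prove three statements.
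\begin{itemize}
\item[(i)] If the $L$-value vanishes, the constant terms of $\bG_i$ are $o(t_i^s)$.
\item[(ii)] Some Fourier coefficient of $\bG_i$ does not tend to zero.
\item[(iii)] If the Selmer group vanishes, $t_i^s\bG_i$ is bounded by the constant terms of $\bG_i$.
\end{itemize}
Everything takes place in characteristic zero, which is why residual hypotheses do not appear.

The main difficulty is (ii). The limits of the Fourier coefficients are $p$-adic Rankin--Selberg values of $f$ against theta series, outside the range of interpolation. We construct theta series which approach an Eisenstein series $p$-adically, and for an Eisenstein series the value factorises. The construction uses discrete logarithms of Siegel units at supersingular points, a device which appears in \cite{DHRV}. Auxiliary primes with convergent Frobenius elements are used for other purposes in \cite{X} and in the work of OpenAI described there.

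\subsubsection{Organisation}
Sections \ref{s:Eis}, \ref{s:nv} and \ref{s:Gal} prove (i), (ii) and (iii) respectively. Section \ref{s:pf} combines them.

\section{Hermitian Eisenstein series}\label{s:Eis}
The goal of this section is Proposition \ref{const}.

\subsubsection{Notation}
Let $f,K,\chi,p$ be as in Theorem \ref{B}, and fix an isomorphism $\BC\simeq\ov\BQ_p$. Limits and the symbols $O$, $o$, $\asymp$ are $p$-adic. Coefficients of Galois representations lie in a large finite extension of $\BQ_p$. Uniformisers correspond to geometric Frobenius elements, and $\BQ_p(-1)$ has Hodge--Tate weight $1$. Let $c$ be complex conjugation, $\eta$ the character of $K/\BQ$, and $|\cdot|$ the norm on the finite ideles $\BA_{K,f}^\times$.

We may twist $f$ by a Dirichlet character and compensate in $\chi$. So we assume that $f$, or a $p$-stabilisation of it, has a $U_p$-eigenvalue $\alpha$ with $\ord_p\alpha\le1/2$. In the \emph{principal series case} $\alpha$ is a Weil number of weight one. In the \emph{special case} $\alpha$ is a root of unity and the nebentypus $\varepsilon$ is unramified at $p$.

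Choose a Hecke character $\omega$ of $K$ of finite order whose restriction $\omega_\BQ$ to the ideles of $\BQ$ is $\varepsilon$. Put
$$\psi=\omega\chi,\qquad \tau=\psi_\BQ=\varepsilon\chi_\BQ,\qquad \vartheta=\chi\psi/\psi^c .$$
The Dirichlet character $\tau$ is even. Call a finite set $S$ of primes \emph{admissible} if $p\notin S$, $\#S\ge2$, the data $f,K,\chi,\omega$ are unramified outside $Sp$, and the primes above $S$ generate the class group of $K$. Put
$$S_\tau=\{v\in S:\tau_v=1\},\qquad s=\begin{cases}\#S_\tau&\text{if }\tau\ne1,\\ \#S_\tau-1&\text{if }\tau=1.\end{cases}$$

\subsection{Elliptic modular forms}\label{ss:ell}
Put $t_i=i!$ and $k_i=2+t_i$, with $i$ large. Forms on $\GL_2$ are taken adelically, and are fixed by the upper unipotent matrices over $\BZ_p$. A sequence of forms of fixed level and weights $k+t_i$ \emph{converges} if, after division by powers of a lift of the Hasse invariant, it converges in one Banach space of overconvergent forms of weight $k$. Convergence is preserved by products, twists, $U_p$, the operators $V_d:q\mapsto q^d$ and tame translations. A sequence of ordinary forms converges once its $q$-expansions do, because ordinary forms make up a module of finite rank over weight space.

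Write $\tau=\tau'\tau''$, with $\tau''$ of $p$-power conductor and $\tau'$ of conductor prime to $p$. The Eisenstein series
$$E'_t=\sum_{(a,S)=(b,p)=1}\tau'(a)\tau''(b)^{-1}b^{t-1}q^{ab},\qquad
E^S_t=\sum_{(a,Sp)=(b,p)=1}\tau(a)b^{t-1}q^{ab}$$
converge along $t=t_i$, since the first is ordinary and the second is a twist of its $p$-depletion. Let $E_0^S=\lim E^S_{t_i}$.

The slope of $\alpha$ is non-critical, and $\alpha$ is a simple root of the Hecke polynomial if $p\nmid N$ \cite{CE}. Hence the eigencurve is \'etale over weight space at $(f,\alpha)$; see \cite{Be} for this theory. Let $f_i$ be the $U_p$-eigenform of weight $k_i$ in the resulting family, with eigenvalue $\alpha_i\to\alpha$. At any fixed level, let $\pr_i$ be the projection onto those vectors in the automorphic representation of $f_i$ which are fixed by $\diag(\BZ_p^\times,1)$ and have $U_p$-eigenvalue $\alpha_i$. The $\pr_i$ are specialisations of one Riesz projector. Its specialisation $\pr$ in weight two is defined on overconvergent forms, and takes values in the representation of $f$. Thus
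\begin{equation}\label{cont}
h_i\to h\implies \pr_i(h_i)\to\pr(h).
\end{equation}

\subsection{Hermitian modular forms}
Let $G_n=\U(n,n)$. Its Siegel parabolic $P$ is generated by the elements $m(a)=\diag(a,a^{*-1})$ and the unipotent elements $n(b)$, $b\in\Her_n$. A form of even weight $k$ is a holomorphic function $F(Z,g)$, $g\in G_n(\BA_f)$, with automorphy factor $\det(\gamma)^{-k/2}\det(c_\gamma Z+d_\gamma)^k$. Let $c_F(B,g)$ be its Fourier coefficient at $B\in\Her_n(\BQ)$. For $a\in\GL_n(K)$ we have
\begin{equation}\label{rat}
c_F(B,m(a)g)=N_{K/\BQ}(\det a)^{-k/2}c_F(a^*Ba,g).
\end{equation}

Levels will be neat and hyperspecial outside $Sp$. At $p$ they consist of the matrices congruent to some $n(b)$ modulo a fixed power of $p$. For integral $y\in K_p^\times$, let $U_y$ be $|y|^{-nk/2}$ times translation by $m(y1_n)$, followed by the average over $n(\Her_n(\BZ_p))$. Call $g$ \emph{standard} if $g\in G_n(\BQ_S)\,m(\GL_n(\cO_{K,p}))$.

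\begin{prop}\label{fam}
Let $n\le2$. Fix a level and a system $\lambda$ of non-zero eigenvalues for the $U_y$. There are a disc $\cW$ about $t=0$ and Hecke modules $\cS\subset\cM$ over $\cO(\cW)$, with $\cS$ and $\cM/\cS$ free of finite rank, satisfying the following.
\begin{itemize}
\item[(1)] The only system of eigenvalues of the $U_y$ on the fibre $\cM_0$ is $\lambda$. If forms of weights $k_i$ have $U_y$-eigenvalues tending to $\lambda$, they lie in $\cM_{t_i}$ for large $i$.
\item[(2)] Fourier coefficients at standard $g$ are linear forms on $\cM$. For $n=1$, those at the standard $m(y)$ separate $\cM_0$. For $n=2$, the $c(0\perp b,g)$ vanish on $\cS$ and separate $\cM_0/\cS_0$.
\item[(3)] For all large and sufficiently divisible integers $t$, the fibre $\cS_t$ consists of classical cusp forms of weight $2+t$.
\end{itemize}
\end{prop}
\begin{proof}
We follow the method of \cite{KL}. The locally symmetric variety is a union of components of a PEL Shimura variety for $\mathrm{GU}(n,n)$. Let $Y$ be its minimal compactification over a $p$-adic field, and $\mathcal L$ the ample Hodge line bundle. Forms of weight $k$ are sections of $\mathcal L^{k/2}$, and cusp forms are those vanishing on the reduced boundary.

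Pull back from the Siegel variety a lift $A$, of weight $a$, of a high power of the Hasse invariant. For small $\delta>0$ the canonical subgroup of the required level exists on the affinoid $|A|\ge p^{-\delta}$, for any $p$ \cite[\S III.2]{Sc}. The locus $Y(\delta)$ where it is the subgroup given by the level structure is a union of connected components of this affinoid. For $y$ a uniformiser at $\fp$, the operator $U_y$ improves overconvergence. So it is compact on $\mathcal B=H^0(Y(\delta),\mathcal L)$ and on the cuspidal subspace $\mathcal B^\circ$.

Division by $A^{t/a}$ turns each Hecke operator in weight $2+t$ into an operator on $\mathcal B$. It is analytic in $t$, as the ratio of the two pullbacks of $A$ is close to $1$. Riesz theory gives summands $\cM$ of $\mathcal B\hat\otimes\cO(\cW)$ and $\cS$ of $\mathcal B^\circ\hat\otimes\cO(\cW)$ satisfying (1), with $\cM_0/\cS_0\subset\mathcal B/\mathcal B^\circ$.

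The cusps in $Y(\delta)$ are represented by standard elements. For $n=1$ each component of $Y(\delta)$ contains a cusp, by Igusa's irreducibility theorem. For $n=2$ the boundary of $Y(\delta)$ is covered by the corresponding loci of modular curves. This gives (2).

Finally, the fractions $F/A^j$ with $F$ a classical cusp form are dense in $\mathcal B^\circ$, because $Y[1/A]$ is affine. So the projections of finitely many of them generate $\cS$, after shrinking $\cW$. For large $t$ their products with $A^{t/a}$ are classical cusp forms, and the projector preserves classical cusp forms.
\end{proof}

We pass from $G_1$ to $\GL_2$ through the identity $\diag(y\ov y,1)=\ov y\,m(y)$. A form $F$ on $G_1$ gives a form $F^\flat$ on $\GL_2$ with central character $\varepsilon$, supported where $\eta\circ\det=1$, such that
$$F^\flat(z,\diag(y\ov y,1))=\int_{\U(1)(\BQ)\backslash\U(1)(\BA_f)}\omega^c(yu)F(z,m(yu))\,du .$$
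All compact groups have volume one. Put $u_y=|y|y\ov y\in\hat\BZ^\times$. The average of $F^\flat(z,\diag(u_y,1))$ over $y$ is
\begin{equation}\label{nat}
F^\natural(z)=\int_{K^\times\backslash\BA_{K,f}^\times}\omega^c(y)|y|^{-k/2}\sum_jc_F(j,m(y))\,q^{j/|y|}\,dy .
\end{equation}

\subsection{Siegel Eisenstein series}
Let $n\in\{2,3\}$ and $k>6$. Let $I_{n,v}$ be the space of smooth functions on $G_n(\BQ_v)$ with $\ff(n(b)m(a)g)=\psi(\det a)|\det a|^{k/2}\ff(g)$, and let $W_B$ be the Whittaker integral on it. A Schwartz function $\phi$ on $\Her_n(\BQ_v)$ determines a section $\ff_\phi$ supported on the big cell with $W_B(\ff_\phi)=\phi(B)$. Embed $G_2$ in $G_3$ by omitting the first coordinate.

\begin{lem}\label{sec}
There are sections $\ff^\circ_\phi\in I_{n,p}$, linear in $\phi$ and fixed by an open subgroup independent of $k$, such that:
\begin{itemize}
\item[(1)] $n(b)$ multiplies $\phi$ by the additive character of $\mathrm{tr}(Bb)$, and $m(a)$ sends $\phi$ to $\psi(\det a)|\det a|^{k/2}\phi(a^*Ba)$;
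\item[(2)] $W_B(\ff^\circ_\phi)=\tau_p(\det B)|\det B|_p^{k-n}\phi(B)$ if $\det B\ne0$;
\item[(3)] for $n=3$, the restriction of $\ff^\circ_\phi$ to $G_2$ is $\ff^\circ_{\phi(0\perp\cdot)}$ times a constant independent of $\phi$.
\end{itemize}
\end{lem}
\begin{proof}
The representation $I_{n,p}$ is irreducible. So it is isomorphic to the one defined by $((\psi^c)^{-1},2n-k)$ in place of $(\psi,k)$. Let $\ff^\circ_\phi$ be the image of the big cell section of the latter. This gives (1).

By uniqueness of the functional $W_B$ for $\det B\ne0$, we have $W_B(\ff^\circ_\phi)=\gamma(B)\phi(B)$ with $\gamma(B)\ne0$. Moreover
$$W_B\circ m(a)=\psi^c(\det a)^{-1}|\det a|^{n-k/2}W_{a^*Ba}.$$
As $p$ splits, the non-degenerate $B$ form a single orbit. Comparison with (1) gives (2), after rescaling.

For $\beta\in\Her_2(\BQ_p)$, the functional $\phi\mapsto W_\beta(\ff_\phi^\circ|_{G_2})$ transforms under the $n(b)$ by the character attached to $0\perp\beta$. So it is a multiple of $\phi(0\perp\beta)$. The same equivariance shows that for $\det\beta\neq0$ the multiple is a constant times $\tau_p(\det\beta)|\det\beta|_p^{k-2}$. A vector of $I_{2,p}$ is determined by its non-degenerate Whittaker values, and (3) follows.
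\end{proof}

Write $B=\left(\begin{smallmatrix}\beta&x\\x^*&j\end{smallmatrix}\right)$ with $j$ a scalar. For a Schwartz function $\varphi$ on $K_p^{n-1}$, let $\phi_p(B)$ be $\varphi(x)$ if $\beta$ and $j$ are $p$-integral, and zero otherwise. Let $\bE_n(\ff,\varphi)$ be the holomorphic Siegel Eisenstein series of weight $k$ with sections $\ff$ at $S$, $\ff^\circ_{\phi_p}$ at $p$, and the spherical ones elsewhere.

By \cite[\S\S18--19]{Sh} and Lemma \ref{sec}, we can rescale $\bE_n$, independently of $\ff$ and $\varphi$, so that for $\ff=\ff_\phi$
\begin{equation}\label{coef}
c(B,m(a))=\psi^c(\det a)^{-1}|\det a|^{n-k/2}(\det B)^{k-n}\,W(a^*Ba)
\end{equation}
if $B>0$, the other coefficients at $m(a)$ being zero. Here
$$W(B)=\phi(B)\phi_p(B)\,\tau_p(\det B)|\det B|_p^{k-n}\prod_{v\nmid Sp}P_v(B,\tau(v)v^{-k}),$$
and $P_v$ is the normalised Siegel series, which vanishes for non-integral $B$. For integral $B$ we need two cases:
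\begin{equation}\label{Siegel}
P_v(B,X)=\begin{cases}
\sum_{0\le e\le\ord_v\det B}(v^3X)^e&\text{if $n=3$ and $\beta$ is unimodular},\\[2pt]
\sum_{v^d\mid B}(v^3X)^d\sum_{0\le e\le\ord_v\det B-2d}(\eta(v)v^2X)^e&\text{if }n=2.
\end{cases}
\end{equation}
The first comes from splitting off $\beta$ in the local density. The second is the Maass relation \cite{Kr}.

\subsection{Pullback}
A sequence of sections $\ff_i$ at $S$, of weights $k_i$, is \emph{bounded} if it has fixed level and is bounded on compact sets. The $\ff_\phi$ with $\phi$ fixed are bounded, and translates of bounded sequences are bounded.

For such a sequence, restrict $\bE_n(\ff_i,\varphi)$ to $G_{n-1}\times G_1$ and apply $F\mapsto\pr_i(F^\flat)$ in the last variable. Denote the result by $\bG_i(\ff_i,\varphi)$ if $n=3$, and by $\bD_i(\ff_i,\varphi)$ if $n=2$. Finitely many fixed Fourier coefficients give coordinates on the images of $\pr$ and the $\pr_i$. We use them to view $\bG_i$ and $\bD_i$ as tuples of forms of fixed level.

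To a Hecke eigenform of weight $k$ on $G_2$ and a split prime $w\nmid Sp$, attach the Satake parameters on $\GL_4(K_w)$ multiplied by $\psi^c(w)(Nw)^{(k-1)/2}$. A representation of $G_K$ is \emph{associated} to the form if these are its Frobenius eigenvalues.

\begin{lem}\label{eig}
The $U_y$-eigenvalue of $\bG_i$ is $\vartheta(y)\alpha_i^{\ord_p(y\ov y)}$, and that of $\bD_i$ is $\psi(y)^{-1}$ times this. The form $\bG_i$ is a Hecke eigenform, with associated representation
\begin{equation}\label{eis}
(V_{f_i}\otimes\chi)\oplus\tau(-1)\oplus\BQ_p(-t_i).
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{sec}(1), the operators $U_y\otimes1$ and $1\otimes U_{\ov y}$ send $\varphi$ to $\psi(y)^{n-1}\varphi(\ov y\,\cdot)$ and $\psi(\ov y)\varphi(\ov y\,\cdot)$ respectively. After $F\mapsto\pr_i(F^\flat)$, the second acts by $\omega(y)^{-1}\alpha_i^{\ord_p(y\ov y)}$. This gives the first assertion.

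The map $F\mapsto\pr_i(F^\flat)$ factors through cuspidal representations $\pi$ of $G_1$ with base change $f_{i/K}\otimes(\omega^c)^{-1}$. We apply the pullback formula (\cite[\S22]{Sh}, \cite[\S11.2]{SU2}). It shows that $\bG_i$ is a sum of Klingen Eisenstein series, unitarily induced from $\psi|\cdot|^{(k_i-3)/2}$ and a similitude conjugate of $\pi^\vee\otimes(\psi\circ\det)$. The latter has base change $f_{i/K}\otimes\chi(\psi^c)^{-1}$, and \eqref{eis} follows.
\end{proof}

\subsection{Constant terms}
\begin{prop}\label{const}
Suppose that $L(1,f_{/K}\otimes\chi)=0$. Then $c_{\bG_i}(0\perp b,g)=o(t_i^s)$ for all $b$ and all standard $g$.
\end{prop}
\begin{proof}
Translation by $g$ only changes the bounded sequence $\ff_i$ and the function $\varphi$, so let $g=1$. The Siegel operator sends a Siegel Eisenstein series to that of the restricted section. By Lemma \ref{sec}(3) it therefore sends $\bE_3(\ff_i,\varphi)$ to $C_i\bE_2(\ff_i|_{G_2},\varphi(0,\cdot))$, with $C_i$ independent of the sections. So it suffices to prove that $C_i=O(t_i^s)$, and that $\bD_i\to0$ for all bounded sequences.

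\emph{The constant $C_i$.} Take $\phi$ and $\phi_p$ to be the characteristic functions of the integral matrices. By \eqref{coef} and \eqref{Siegel}, the coefficient of $\bE_3|_{G_2\times G_1}$ at $\beta=1_2$ is $\theta E'_{t_i}$, where $\theta=\sum_{x\in\cO_K^2}q^{x^*x}$. Translate by the Weyl element of $G_1$ at the primes in $S$.

We compute the constant term by the Siegel operator in the last coordinate; by symmetry it has the same constant $C_i$. The restricted section is the big cell section of $\int\phi(\beta,x,j)\,dx\,dj$. So the constant term is $C_i$ times a non-zero number independent of $i$. Hence $C_i$ is bounded by a multiple of the constant term of $E'_{t_i}|\gamma$, where $\gamma\in\SL_2(\BZ)$ is close to $1$ at $p$ and to the Weyl element at $S$.

By Hecke's formula and the functional equation, this constant term is
$$O\Big(L(1-t_i,\tau^{-1})\prod_{v\in S}(1-\tau(v)v^{-t_i})\Big).$$
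The product is $O(t_i^{\#S_\tau})$. By Kubota--Leopoldt the $L$-value is $O(1)$ if $\tau\ne1$, and $O(t_i^{-1})$ if $\tau=1$.

\emph{Big cell sections.} Let $\ff_i=\ff_\phi$ on $G_2$. Translation by a standard $m(y)$ preserves this shape up to bounded scalars. By Lemma \ref{eig} and Proposition \ref{fam}(2), it thus suffices to show that $c_{\bD_i}(b,1)\to0$ for each $b>0$.

Let $F$ be the $b$-th coefficient of $\bE_2|_{G_1\times G_1}$. In \eqref{coef} put $j=e+x\ov x/b$, so that $\det B=be$. The function $\phi$ is a finite sum of products of a function of $x$ and a function of $e$. By \eqref{Siegel} so are the other local factors, apart from integrality conditions on $j$ at $p$ and at the primes dividing $b$. These conditions are imposed by a power of $U_p$ and by averages of tame unipotent translations.

So $F^\flat$ is a finite sum, with bounded coefficients, of tame translates of forms $U_p^r(\theta\,\mathcal E_i)$. Here $\theta$ is a fixed theta series of weight one, whose value at $\diag(y\ov y,1)$ is
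$$|y|^{1/2}\int\chi^c(yu)^{-1}\sum_{x\in K}\phi_1(xyu)\,q^{p^rx\ov x/b}\,du$$
for a Schwartz function $\phi_1$. It lies in the automorphic induction of $\chi^{-1}$. The sum over $e$ gives $\mathcal E_i$, an ordinary Eisenstein series of weight $1+t_i$ for the pair $(1,\tau\eta)$. Its coefficients are divisor sums, and it converges to a classical Eisenstein series $\mathcal E$ of weight one for the same pair.

By the Rankin--Selberg method, the Petersson product of $\theta\mathcal E$ with a vector in the representation of $f$ is a multiple of $\ov{L(1,f_{/K}\otimes\chi)}$. Indeed the local integrals converge at the centre, since the representations are tempered. Hence $\pr(\theta\mathcal E)=0$, and $\pr_i(F^\flat)\to0$ by \eqref{cont}.

\emph{General sections.} The property $\bD_i\to0$ is preserved by bounded linear combinations, and by translation under $(G_1\times G_1)(\BQ_S)$. View $P\backslash G_2$ as a variety of planes in a sum $W_1\oplus W_2$ of two planes. The translates of the big cell cover all planes other than $W_1$ and $W_2$, and these two are defined over $\BQ_v$ only for split $v$. By a partition of unity, $\bD_i\to0$ whenever the $\ff_i$ vanish at these two points at each split $v\in S$.

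This applies to $\prod_v(h_v-1)\ff_i$, for any $h_v\in\SL_2(\BQ_v)$ in the second factor at the split $v\in S$. No local component of $f$ has an $\SL_2$-invariant vector. So finitely many of the operators $\prod_v(h_v-1)$ are jointly injective on the image of $\pr$ at our level. It follows that $\bD_i(\ff_i,\varphi)\to0$.
\end{proof}

\section{Non-vanishing}\label{s:nv}
Call a Schwartz function $\varphi=\varphi_\fp\otimes\varphi_{\ov\fp}$ on $K_p^2$ \emph{good} if, in the special case, $\varphi_w$ is the characteristic function of $\cO_w^2$ whenever $\chi_w$ is unramified. In the principal series case there is no condition. This section proves the following.

\begin{prop}\label{nv}
There are an admissible $S$, a Schwartz function $\phi$ and a good $\varphi$ such that some Fourier coefficient of $\bG_i(\ff_\phi,\varphi)$ at a standard element does not tend to zero.
\end{prop}

\subsection{Fourier coefficients}
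Let $(\cV,Q)$ be a positive definite Hermitian plane. Let $\Phi$ be a Schwartz function on $\cV\otimes\BA_f$, supported where $Q\in\hat\BZ$ and $Q_p\in\BZ_p^\times$. Suppose that outside $Sp$ it is the characteristic function of a self-dual lattice. Put
$$\Theta_\Phi=\int_{K^\times\backslash\BA_{K,f}^\times}\chi^c(y)^{-1}\sum_{x\in\cV}\Phi(xy)\,q^{Q(x)/|y|}\,dy .$$

\begin{lem}\label{red}
If $\pr(\Theta_\Phi E_0^S)\ne0$, then Proposition \ref{nv} holds for $S$.
\end{lem}
\begin{proof}
We may assume that $\Phi$ is a pure tensor. Choose a basis of $\cV$ which spans the self-dual lattice outside $Sp$. Define $\beta$ by $x^*\beta^{-1}x=p^{-r}Q(x)$, with $r$ so large that $\beta$ is $p$-integral and $\tau_p(1+p^r\BZ_p)=1$. Put $j=p^{-r}(Q(x)+e)$, so that $\det B=p^{-r}e\det\beta$.

Choose $\phi$ with $\phi(\beta,x,j)=\Phi_S(x)1_{\BZ_S}(e)$, and take $\varphi=\Phi_p\cdot(\tau_p\circ Q)^{-1}$. When $j$ is $p$-integral we have $e\equiv-Q(x)\bmod p^r$. So the factor $\tau_p(\det B)$ in \eqref{coef} cancels $(\tau_p\circ Q)^{-1}$ up to a constant.

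Let $F$ be the coefficient of $\bE_3|_{G_2\times G_1}$ at $\beta$. Substituting \eqref{coef} and \eqref{Siegel} in \eqref{nat} gives
$$F^\natural=(\text{a $p$-adic unit})\cdot U_p^r(\Theta_\Phi E^S_{t_i}).$$
By \eqref{cont}, $c_{\bG_i}(\beta,1)$ does not tend to zero.

It remains to make $\varphi$ good in the special case. By the proof of Lemma \ref{eig}, replacing $\varphi$ by $\varphi(y\,\cdot)$ multiplies $\bG_i$ by $\chi(y)^{-1}\varepsilon(y\ov y)^{-1}\alpha_i^{\ord_p(y\ov y)}$. If $\chi_w$ is unramified we may therefore average $\varphi_w$ over $\cO_w^\times$. It then becomes a combination of characteristic functions of lattices.

So we may assume that $\varphi=\varphi_0(a^*\cdot)$, with $\varphi_0$ good and $a\in\GL_2(K_p)$. After scaling $a$, we may also assume that $a^*\beta a$ is integral. By Lemma \ref{sec}(1) and \eqref{rat}, our coefficient is then a unit times a coefficient of $\bG_i(\ff_\phi,\varphi_0)$ at a standard element.
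\end{proof}

\subsection{A product of Eisenstein series}
Fix a prime $\ell_0\equiv1\bmod4$, different from $p$, at which $f,K,\chi$ are unramified. Let $\nu_0$ be the Legendre symbol modulo $\ell_0$, and fix an admissible set $S_0\ni\ell_0$. For a character $\nu_1$ of large conductor $p^r$, put
$$\nu=\nu_0\nu_1,\qquad\mu=(\chi_\BQ\nu)^{-1},\qquad h=\sum_{(ab,S_0p)=1}\mu(a)\nu(b)\,b\,q^{ab}.$$
Then $h$ is an Eisenstein series of weight two, which at $p$ is new of level $p^{2r}$.

\begin{lem}\label{prod}
For infinitely many $\nu_1$ there is a product $d$ of primes in $S_0$ such that $\pr(V_dh\cdot E_0^{S_0})\ne0$.
\end{lem}
\begin{proof}
We use the family of overconvergent modular symbols through $(f,\alpha)$, constructed by Stevens (see \cite{Be}). It gives periods $\Omega_i^\pm$ with two properties. First, the $\pm$-parts of $\int f_i(z)z^jdz$, divided by $\Omega^\pm_i$, are bounded uniformly in $i$, in $0\le j\le t_i$ and in the path between cusps. Second, the associated $p$-adic $L$-functions tend to that of $f$.

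Write $L_p(f_i,\xi,j)$ for the value at the character $\xi(x)x^j$. For fixed $\xi$ whose conductor has $p$-part $p^r>1$, and $0\le j\le t_i$, we have
\begin{equation}\label{int}
L_p(f_i,\xi,j)\asymp p^{rj}\,\frac{j!\,L(j+1,f_i,\xi^{-1})}{(2\pi\sqrt{-1})^{j+1}\Omega_i^\pm},\qquad\pm=(-1)^j\xi(-1).
\end{equation}

By Rohrlich \cite{Ro}, $L_p(f,\mu,0)\neq0$ for almost all $\nu_1$. We claim that $L_p(f,\nu,-1)\ne0$ for infinitely many $\nu_1$. These numbers are the integrals of $\nu_1$ against a distribution on $\BZ_p^\times$ of order at most $1/2$, which is non-zero by \cite{Ro}. Suppose that almost all of them vanish. Then for large $n$ the mass of $a+p^n\BZ_p$ is $p^{-n}$ times a fixed locally constant function of $a$. The growth condition forces this function, and hence the distribution, to vanish. This proves the claim.

Take $\nu_1$ of large order for which both values are non-zero. For forms of weight $k$ and level $M$, put $F|W_M=M^{-1}z^{-k}F(-1/Mz)$ and
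$$[F,F']=\int_{\Gamma_1(M)\backslash\mathfrak H}F(-\ov z)\,(F'|W_M)(z)\,(z-\ov z)^{k-2}\,dz\wedge d\ov z .$$
The Hecke operators, $U_p$ included, are self-adjoint for this pairing. It is the cup product of the modular symbols with respect to the integral kernel $(1-Mzz')^{k-2}$, and the $\pm$-parts are isotropic. Hence, for $d_1,d_2$ prime to $p$,
\begin{equation}\label{cup}
[V_{d_1}f_i,V_{d_2}f_i]=O(\Omega_i^+\Omega_i^-).
\end{equation}

Let $M_h$ be the level of $h$. Let $n_0$ be the least positive index of a non-zero coefficient of $h|W_{M_h}$; it is a product of primes in $S_0$. Put $F_i=\sum_{(n,S_0)=1}a_n(f_i)q^{n_0n}$. Take $d$ sufficiently divisible and $M=dM_h$, so that $(V_dh)|W_M$ is a multiple of $h|W_{M_h}$.

Since $h$ is $p$-depleted, $U_p$ kills the product of $V_dh$ with any series in $q^p$. So in computing $\pr_i(V_dh\cdot E^{S_0}_{t_i})$ we may replace $E_{t_i}^{S_0}$ by
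$$\sum_{(a,M)=1}\tau(a)b^{t_i-1}q^{ab}=\frac{(t_i-1)!}{2(2\pi\sqrt{-1})^{t_i}}\sum_{\substack{a,b\in\BZ\\(a,M)=1}}\frac{\tau(a)}{(az+b)^{t_i}} .$$
Apply $W_M$ and unfold. With the Euler factors at $M$ removed, we obtain
$$[F_i,\pr_i(V_dh\cdot E^{S_0}_{t_i})]\asymp M^{t_i}\cdot\frac{(t_i-1)!\,L^{(M)}(t_i,f_i,\nu^{-1})}{(2\pi\sqrt{-1})^{t_i}}\cdot\frac{t_i!\,L^{(M)}(t_i+1,f_i,\mu^{-1})}{(2\pi\sqrt{-1})^{t_i+1}} .$$
The removed factors have non-zero limits, as $\nu_1$ has large order. Also $M^{t_i}\asymp p^{2rt_i}$, and $\mu\nu$ is even. By \eqref{int} the right side is
$$\asymp\Omega_i^+\Omega_i^-\,L_p(f_i,\nu,t_i-1)\,L_p(f_i,\mu,t_i)\asymp\Omega_i^+\Omega_i^- .$$
If $\pr(V_dh\cdot E_0^{S_0})$ were zero, the left side would be $o(\Omega_i^+\Omega_i^-)$ by \eqref{cont} and \eqref{cup}.
\end{proof}

\subsection{Siegel units at supersingular points}
We now approximate a stabilisation of $V_dh$ by theta series.

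\subsubsection{An elliptic unit}
Consider the Hecke character $\xi(y)=\chi^c(y)^{-1}\nu(u_y)$. Fix $\nu_1$ and $d$ as in Lemma \ref{prod}, with $\nu_1$ of such large order that $\xi_w\ne1$ for all $w\mid S_0p$. Let $M$ be a sufficiently divisible integer whose prime factors are $p$ and those in $S_0$. Let $H$ be the ray class field of $K$ modulo $M$.

Let $g$ be the $24M$-th power of the Siegel unit $g_{0,1/M}$. It is a unit on $Y_1(M)$ over $\BZ[1/M]$. For $n$ prime to $M$, the distribution relation \cite[\S1]{K} gives
\begin{equation}\label{dist}
\prod_{C\subset A,\ \#C=n}g(A/C,P)=\prod_{ab=n}g(A,aP)^b .
\end{equation}

Let $A$ be an elliptic curve with CM by $\cO_K$, and $P$ an $\cO_K$-generator of $A[M]$. For an idele $y$, let $(A_y,P_y)$ be the pair obtained by multiplying the Tate module and $P$ by $y$. Summing over the ray class group, put
$$\bu=\sum_yg(A_y,P_y)\otimes\xi(y)\in\cO_H^\times\otimes\ov\BZ_p .$$
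By Kronecker's limit formula \cite[II.5]{dS} and the choice of $\nu_1$, the element $\bu$ is not torsion. Let $\kappa_\bu:G_{H(\mu_{p^\infty})}\to\ov\BZ_p$ be its Kummer homomorphism. Put $e=2\,\#(\BZ/M)^\times$.

\begin{lem}\label{gam}
There is $\gamma\in G_\BQ$ such that:
\begin{itemize}
\item[(1)] the cyclotomic character of $\gamma$ in $\hat\BZ^\times$ is a non-square at $\ell_0$, and is $-1$ elsewhere;
\item[(2)] $\gamma$ has non-zero trace on $V_f$;
\item[(3)] $\gamma^e$ fixes $H(\mu_{p^\infty})$, and $\kappa_\bu(\gamma^e)\ne0$.
\end{itemize}
\end{lem}
\begin{proof}
Since $f$ has no CM, $V_f$ is absolutely irreducible on $G_{\BQ^{\rm ab}}$. So the trace does not vanish on any coset of this subgroup, and (1) and (2) can be met. Then $\gamma\notin G_K$, and $\gamma^2$ acts on $K^{\rm ab}$ as the transfer of $\gamma$. Hence $\gamma^e$ fixes $H(\mu_{p^\infty})$. Also $\gamma^2\bu=\bu$, because $\xi_\BQ=(\chi_\BQ\nu^2)^{-1}$ is even and unramified at $\ell_0$.

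We claim that $\bu-\gamma\bu$ is not torsion. If $\xi\ne\xi^c$, then $\bu$ and $\gamma\bu$ lie in different eigenspaces for $G_K$. If $\xi=\xi^c$, Dirichlet's unit theorem shows that $G_\BQ$ acts on the line through $\bu$ by the even extension of $\xi^{\pm1}$. This is $\nu_0$ times an even character unramified at $\ell_0$, so $\gamma$ acts by $-1$. The claim follows.

Let $L$ be the field cut out by $V_f$ over $H(\mu_{p^\infty})$. For $\sigma\in G_L$ the element $\sigma\gamma$ still satisfies (1) and (2), and
$$\kappa_\bu((\sigma\gamma)^e)=\kappa_\bu(\gamma^e)+\tfrac e2\,\kappa_{\bu-\gamma\bu}(\sigma).$$
The Lie algebra of $\mathrm{Gal}(L/H)$ is reductive and its centre acts non-trivially on $\BQ_p(1)$. So $H^1(L/H,\BQ_p(1))=0$, and $\kappa_{\bu-\gamma\bu}$ is non-zero on $G_L$. A suitable $\sigma\gamma$ therefore satisfies (3).
\end{proof}

\subsubsection{Proof of Proposition \ref{nv}}
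By Chebotarev, choose primes $\ell=\ell_m\nmid M$, for $m\ge1$, and places of $\ov\BQ$ above them, whose arithmetic Frobenius elements tend to $\gamma$. We may assume that $\ell$ is inert in $K$ and $\ell\equiv-1\bmod p^m$. The power residue symbol gives $\Log:\BF_{\ell^e}^\times\to\BZ/p^m$, and we may assume that $\Log\,\bu\equiv\kappa_\bu(\gamma^e)\bmod p^m$.

Every supersingular curve $A'$ in characteristic $\ell$ has a model over $\BF_{\ell^2}$ with Frobenius $-\ell$. So $g(A',P')\in\BF_{\ell^e}^\times$ for all $P'$ of order $M$. Let $\lambda(A',P')\in\BZ$ be a lift of its $\Log$.

The reduction of $A$, denoted by the same letter, is supersingular. So $\Hom(A,A')\otimes\BQ$ is a definite Hermitian plane for $Q=d\cdot\deg$. Define
$$\Phi_{A'}(x)=\nu(\deg x)\,\lambda(A',xP)$$
if $x\in\Hom(A,A')\otimes\hat\BZ$ has degree prime to $M$, and $\Phi_{A'}(x)=0$ otherwise. This function is allowed in Lemma \ref{red} for $S=S_0\cup\{\ell\}$. Put
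$$\Theta_m=[H:K]\sum_{A'}\frac{\Theta_{\Phi_{A'}}}{\#\mathrm{Aut}(A')} .$$
It has weight two and level $\Gamma_1(M')\cap\Gamma_0(\ell)$, with $M'$ independent of $m$.

For $n$ prime to $M$, the coefficient of $q^{dn}$ in $\Theta_m$ is
$$\nu(n)\sum_y\xi(y)\sum_{C\subset A_y,\ \#C=n}\lambda(A_y/C,P_y),$$
and the other coefficients vanish. The only subgroup scheme of order $\ell^j$ is the kernel of a power of Frobenius, and passing to the quotient multiplies $\lambda$ by $\ell^j$. Replacing $P$ by $aP$ multiplies $\bu$ by $(\chi_\BQ\nu^2)^{-1}(a)$. So \eqref{dist} gives a congruence of $q$-expansions
\begin{equation}\label{cong}
\Theta_m\equiv\kappa_\bu(\gamma^e)\,(1-\mu(\ell)V_\ell)V_dh\pmod{p^m}.
\end{equation}

The difference of the two sides tends to zero uniformly on the whole modular curve. To see this, let $a_j$ be its multiplicities along the components $C_j$ of the special fibre of the regular model at $p$. They satisfy $\sum_ja_j(C_j\cdot C_k)\le\deg(\underline\omega^2|_{C_k})$. Adding $\Gamma_0(\ell)$-structure keeps the components irreducible, and multiplies all these intersection numbers and degrees by $\ell+1$. So the differences $a_j-a_k$ are bounded independently of $\ell$.

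Now multiply \eqref{cong} by $E_0^S=(1-\tau(\ell)V_\ell)E_0^{S_0}$, take the trace to level prime to $\ell$, and apply $\pr$. For $F$ of weight $k$ and level prime to $\ell$ we have
$$\Tr F=(\ell+1)F,\qquad\Tr(V_\ell F)=\ell^{1-k}\langle\ell\rangle^{-1}T_\ell F.$$
Here $\ell\to-1$, $\tau(\ell)=\varepsilon(\ell)=1$ and $\mu(\ell)=\nu(\ell)$. So $\ell+1$ and the $T_\ell$-eigenvalues of $h$ and $E_0^{S_0}$ tend to zero. Of the four terms in the product, only the one with $V_\ell$ on both factors survives:
$$\Tr\,\pr(\Theta_mE_0^S)=\kappa_\bu(\gamma^e)\,\mu(\ell)\,\ell^{-1}a_\ell(f)\,\pr(V_dh\cdot E_0^{S_0})+o(1).$$
By Lemmas \ref{prod} and \ref{gam} this is non-zero for large $m$. So Lemma \ref{red} applies to one of the $\Phi_{A'}$.\qed

\section{Cusp forms and Selmer groups}\label{s:Gal}
Fix an admissible $S$, a Schwartz function $\phi$ and a good $\varphi$, and put $\bG_i=\bG_i(\ff_\phi,\varphi)$. Throughout this section we assume that $\Hf(K,V_f(1)\otimes\chi)=0$. The aim is the following estimate.

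\begin{prop}\label{est}
There are finitely many $b_j$ and standard $g_j$ such that, for all $\beta$ and all standard $g$,
$$t_i^s\,c_{\bG_i}(\beta,g)=O\big(\max_j|c_{\bG_i}(0\perp b_j,g_j)|_p\big).$$
\end{prop}

\subsection{Galois representations}\label{ss:gal}
A cuspidal eigenform of weight $k\ge4$ on $G_2$ has an associated semisimple representation $r$, unramified outside $Sp$. We use the following properties, which come from \cite[Thm.~1.2 \& Cor.~1.3]{HLTT}, \cite{Ca} and \cite[Thm.~1.2]{BC2}.
\begin{itemize}
\item[(a)] At $w\mid p$, $r$ is de Rham with weights $0,1,k-2,k-1$, and is compatible with the local Langlands correspondence.
\item[(b)] $r$ is a sum of blocks $r_j\oplus r_j(-1)\oplus\dots\oplus r_j(1-m_j)$, with $r_j$ pure of weight $k-m_j$.
\item[(c)] $r^c\simeq r^\vee\otimes\varsigma$, where $\varsigma=\tau(1-k)$. On an irreducible constituent satisfying the same relation, the pairing with $\langle gx,g^cy\rangle=\varsigma(g)\langle x,y\rangle$ is symmetric.
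\end{itemize}

Apply Proposition \ref{fam} to the level of $\bG_i$ and to $\lambda(y)=\vartheta(y)\alpha^{\ord_p(y\ov y)}$. In the special case, whenever $\chi_w$ is unramified, we pass to the summand on which $m(\GL_2(\cO_{\ov w}))$ acts by $\psi\circ\det$. As $\varphi$ is good, $\bG_i\in\cM_{t_i}$ in either case.

Let $\cO$ be the local ring of $\cW$ at $0$, a henselian discrete valuation ring. The spherical Hecke algebra over $\cO$ at the split primes outside $Sp$ acts on $\cS\otimes\cO$. It also has an Eisenstein character with values in $\cO$, which interpolates \eqref{eis}. Let $\BT$ be the local factor, containing this character, of its image in $\mathrm{End}(\cS\otimes\cO)\times\cO$.

By Proposition \ref{fam}(3), classical points are dense and $\BT$ is reduced. So $\BT$ carries a continuous pseudocharacter of $G_K$ interpolating the associated representations (cf.~\cite[\S7.5]{BC1}). Its reduction is the trace of
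$$\rho\oplus\chi_1\oplus\chi_2,\qquad\rho=V_f\otimes\chi,\quad\chi_1=\tau(-1),\quad\chi_2=1 .$$
Here $\rho$ is absolutely irreducible.

A \emph{cuspidal branch} is the normalisation $R$ of the quotient of $\BT$ by a minimal prime in the support of $\cS$. We replace it freely by finite extensions. It is the local ring of a point on a smooth rigid curve, at which classical points accumulate.

We may assume that the pseudocharacter over $\mathrm{Frac}\,R$ comes from a sum $r$ of absolutely irreducible representations. We may also assume that a system of $U_y$-eigenvalues on the branch takes values in $R$. A stable $R$-lattice $T\subset r$ extends to an affinoid neighbourhood \cite[Lem.~4.3.7]{BC1}. Let $\ov T$ be its reduction, a representation in characteristic zero.

\subsection{Local conditions at $p$}
\begin{lem}\label{loc}
Let $w\mid p$.
\begin{itemize}
\item[(1)] A quotient $X$ of $\ov T$ with $0\to\rho\to X\to\chi_1\to0$ is de Rham at $w$.
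\item[(2)] A quotient $X'$ of $\ov T$ with $0\to\chi_2\to X'\to\chi_1\to0$ splits at $w$.
\end{itemize}
\end{lem}
\begin{proof}
At a nearby classical point the eigenform has non-zero $U_y$-eigenvalues. So it has non-zero image in the Jacquet module of its local component $\Pi_w$, for the parabolic of type $(2,2)$ in $\GL_4(K_w)$. Let $\pi_1\otimes\pi_2$ be an irreducible quotient of the representation generated by this image, in the unitary normalisation. The central character of $\pi_1$ is $|y|^{k-2}U_y$.

Put $W=\wedge^2T\otimes(\chi\chi_1)^{-1}$. Let $\boldsymbol\alpha=\vartheta(y)^{-1}U_y\in R$ for $y$ a uniformiser at $w$; its reduction is $\alpha$. By (a), $D_{\rm pst}(W)$ has at classical points an unramified Frobenius eigenvector with eigenvalue $\boldsymbol\alpha$. The weights of $W$ are non-negative and $\ord_p\boldsymbol\alpha<1$, so monodromy kills this vector.

\emph{Principal series case.} We have shown that $\Fil^0D_\cris(W)$ has a Frobenius eigenvector with eigenvalue $\boldsymbol\alpha$ at the classical points. Such eigenvectors form the $H^0$ of an unramified twist of the $(\varphi,\Gamma)$-module of $W$. Its non-vanishing is a closed condition, by the finiteness and base change theorems of \cite{KPX}. So there is a non-zero $x\in\Fil^0D_\cris(\ov W)$ with eigenvalue $\alpha$.

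The constituents of $\ov W$ are
$$V_f,\qquad V_f\otimes\tau^{-1}(1),\qquad(\chi^c)^{-1},\qquad\chi^{-1}.$$
Their Frobenius weights are $1,-1,0,0$, so $\alpha$ occurs only in the first.

In case (1), $\ov W$ has a quotient $X_1$, a twist of $X^\vee$, with $0\to(\chi^c)^{-1}\to X_1\to V_f\to0$. The image of $x$ in $D_\dR(V_f)$ is non-zero. It does not lie in $\Fil^1$, by weak admissibility and $\ord_p\alpha<1$. The line $\Fil^1$ also lifts to $D_\dR(X_1)$, since $H^1(K_w,\Fil^1B_\dR\otimes(\chi^c)^{-1})=0$. Hence $X_1$ and $X$ are de Rham.

In case (2), $\rho$ is a subrepresentation of $\ov T$. Put $X_2=X'\otimes\chi_1^{-1}$. Then $\ov W$ has a filtration with graded pieces $(\chi^c)^{-1}$, $V_f\otimes X_2$ and $\chi^{-1}$. So $x$ gives a non-zero eigenvector in $\Fil^0D_\cris(V_f\otimes X_2)$.

Pass to a field $\BQ_p(\mu_{p^n})$ over which $V_f$ is crystalline. By Frobenius weights this eigenvector is $v\otimes x_2$, where $v\notin\Fil^1$ has eigenvalue $\alpha$ and $x_2\in D_\cris(X_2)$ has eigenvalue $1$. Then $x_2\in\Fil^0$. So $X_2$ has a non-zero invariant vector over this field, and it splits.

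\emph{Special case.} Now $\boldsymbol\alpha$ is a $p$-adic unit. At classical points the two Frobenius slopes coming from $\pi_1$ add up to $1$, and those from $\pi_2$ are at least $k-2$. By weak admissibility, $\pi_1$ corresponds to a stable plane with weights $0,1$. By properness of the Grassmannian, these planes give a $G_{K_w}$-stable direct summand $D\subset T$, after enlarging $R$.

At $w$, the representation $\rho$ has a unique stable line $\rho_0=\mathrm{unr}(\alpha)\chi_w$, with quotient $\rho_0(-1)$, and $\rho$ is not potentially crystalline. We have $\det\ov D=\rho_0\chi_1$.

The slopes also show that $\pi_1$ and $\pi_2$ are unlinked, so $\Pi_w=\pi_1\times\pi_2$. If $\chi_{\ov w}$ is unramified, then $\pi_1$ is a twist of a spherical representation, by our choice of summand. Then $\ov D$ is potentially crystalline by (a) and \cite{BeCo}. Likewise, if $\chi_w$ is unramified then $\ov T/\ov D$ is potentially crystalline; here \cite{BeCo} is applied to the Tate twist $(T/D)(t)$.

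Consider the subspaces which $\ov D$ induces on the graded pieces of a composition series of $\ov T$ passing through $X$ or $X'$. Suppose that it induces all of $\rho$. Then $\ov D\simeq\rho$ and $\rho_0(-1)=\chi_1$, so $\chi_{\ov w}$ is unramified, a contradiction. Suppose that it induces zero on $\rho$. Then $\ov T/\ov D\simeq\rho$ and $\rho_0=1$, so $\chi_w$ is unramified, again a contradiction.

So $\ov D$ induces $\rho_0$ on $\rho$. In view of its determinant, it induces all of $\chi_1$ and zero on $\chi_2$. Its image therefore splits $X'$, respectively $X/\rho_0$. In the latter case the class of $X$ comes from $H^1(K_w,\rho_0\tau^{-1}(1))$, all of whose classes are de Rham by Kummer theory.
\end{proof}

\subsection{A Hecke operator vanishing on cusp forms}
Let $v\in S_\tau$. Fix a prime $w\mid v$, of norm $q_w$, and a lift $\sigma$ of geometric Frobenius. Then $\chi_1(\sigma)=q_w$ and $\chi_2(\sigma)=1$. The eigenvalues of $\rho(\sigma)$ either have weight one, or are $\zeta$ and $q_w\zeta$ for a root of unity $\zeta$. In the second case $\rho$ has non-zero monodromy.

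By Hensel's lemma, the characteristic polynomial of $\sigma$ over $\BT$ has monic factors $P_1$ and $P_2$ collecting the roots which reduce to $q_w$ and to $1$ respectively. They have a common degree $d$, equal to $2$ if $\zeta=1$ and to $1$ otherwise. Put
$$x_v=P_1(0)-q_w^{d}P_2(0)\in\BT .$$

On a stable lattice, monodromy maps the $P_1$-part to the $P_2$-part and divides Frobenius eigenvalues by $q_w$. If it is an isomorphism on the reductions, it is an isomorphism. Hence, when $d=2$, the eigenvalues of $\sigma$ on any deformation of $\rho$ have ratio $q_w$. It follows that the Eisenstein character sends $x_v$ to a unit times $q_w^t-1$, which has a simple zero at $t=0$.

\begin{lem}\label{branch}
On each cuspidal branch, $x_v$ vanishes for some $v\in S_\tau$. If $\tau=1$, it vanishes for at least two such $v$.
\end{lem}
\begin{proof}
Let $r'$ be the irreducible constituent of $r$ whose reduction contains $\chi_1$.

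Suppose first that $r'$ is a character. By (c), $r$ also contains a character $r''$ lifting $\chi_2$, and the remaining constituent lifts $\rho$. At nearby classical points the weight of $r'$, being the sum of its two Hodge--Tate weights, is $p$-adically close to $2$. But $k-1$ is close to $1$. So $r'$ lies in a block of (b) with $m_j>1$, and $r''=r'(1)$. Hence $\tau|_{G_K}=1$, and $\tau=1$ since it is even. Moreover $x_v=0$ for all $v\in S$, and $\#S\ge2$.

Now suppose that $\dim r'>1$. Let $\mathcal R$ be the image of $R[G_K]$ in $\mathrm{End}(r')$, and $e_1\in\mathcal R$ an idempotent lifting the projector onto $\chi_1$. If the reduction of $r'$ contains $\chi_2$, then $r'$ carries the symmetric pairing of (c). In that case we choose $e_1$ orthogonal to its adjoint $e_2$, which lifts the projector onto $\chi_2$ \cite[Lem.~1.8.2]{BC1}.

Let $v_1$ span $e_1r'$, and let $T$ be the sum of $\mathcal Rv_1$ and a lattice in the other constituents. The only irreducible quotient of $\mathcal Rv_1$ is $\chi_1$. So $\ov T$ has a non-split quotient $X$ or $X'$ as in Lemma \ref{loc}.

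Put $V=V_f(1)\otimes\chi$. An extension $X$ gives a non-zero class in $H^1(K,\rho\chi_1^{-1})$, and $\rho\chi_1^{-1}\simeq(V^\vee(1))^c$. This representation is pure of weight $-1$ at every finite place. So its local $H^1$ vanishes away from $p$, and $H^1_{\rm g}=\Hf$ above $p$. Lemma \ref{loc}(1) then gives $\Hf(K,V^\vee(1))\ne0$. By the Greenberg--Wiles formula this space has the same dimension as $\Hf(K,V)$, contrary to our assumption.

So we have a non-split $X'$. Let $v_2$ generate $e_2\mathcal Rv_1$, and write $e_2gv_1=b(g)v_2$. Then $b(g)$ is a fixed multiple of $\langle gv_1,v_1\rangle$, and symmetry gives $b(g)=\varsigma(g)\,b((g^c)^{-1})$. For the cocycle $z=\ov b/\chi_1$ of $X'$ this reads $z(g^c)=-z(g)$. As $\tau^{-1}(1)$ is odd, the class descends to $H^1(\BQ,\tau^{-1}(1))$. It is unramified outside $Sp$, and trivial at $p$ by Lemma \ref{loc}(2).

By Kummer theory this class is a non-zero $p$-adic combination of $S$-units of the abelian field cut out by $\tau$. Its valuations vanish outside $S_\tau$. By Brumer's theorem \cite{Br} it is not a combination of units, so it is ramified at some $v\in S_\tau$. If $\tau=1$ it is ramified at two primes at least, because $\log_pv\ne0$.

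At such a prime $v$ the monodromy of $X'$ is non-zero. So is that of $\rho$ if $d=2$. Hence monodromy maps the $P_1$-part of $\ov T$ isomorphically onto the $P_2$-part, and $x_v=0$ in $R$.
\end{proof}

\subsubsection{Proof of Proposition \ref{est}}
Let $x$ be the product of the $x_v$ for $v\in S_\tau$, with one factor omitted if $\tau=1$. By Lemma \ref{branch} it vanishes on every cuspidal branch. Its image under the Eisenstein character is a unit times $t^s$.

Lift $x$ to a Hecke operator which kills all of $\cS$, shrinking $\cW$ if necessary. It induces an $\cO(\cW)$-linear map $\cM/\cS\to\cM$. By Proposition \ref{fam}(2), finitely many of the $c(0\perp b_j,g_j)$ are coordinates on $\cM/\cS$ near $t=0$. So $c(\beta,g)\circ x$ is an $\cO(\cW)$-linear combination of them. Now evaluate at $\bG_i$, on which $x$ acts by a scalar $\asymp t_i^s$.\qed

\section{Proofs of main results}\label{s:pf}
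\subsection{$p$-converse}
\begin{proof}[Proof of Theorem \ref{B}]
Suppose that the Selmer group and the $L$-value both vanish. Choose $S,\phi,\varphi$ by Proposition \ref{nv}. Propositions \ref{const} and \ref{est} give $t_i^s\,c_{\bG_i}(\beta,g)=o(t_i^s)$ for all $\beta$ and all standard $g$. So all these coefficients tend to zero, contrary to the choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Ribet \cite{Ri2} and Khare--Wintenberger \cite{KW}, $E$ is an isogeny factor over $\ov\BQ$ of the abelian variety attached to a non-CM newform $f$ of weight two. So $V_pE$ and $V_f(1)$ become isomorphic on an open subgroup of $G_K$. They remain absolutely irreducible there. Hence $V_pE\simeq V_f(1)\otimes\chi$ after extending scalars, for a character $\chi$ of finite order, and $L(s,E_{/K})=L(s,f_{/K}\otimes\chi)$.

The hypothesis at $\fp$ makes the Weil group representation of $V_f$ at $p$ reducible. So $f$ is not supercuspidal at $p$. Since $\dim\Hf(K,V_pE)$ is the corank of $\Sel_{p^\infty}(E_{/K})$, Theorem \ref{B} applies.
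\end{proof}

\subsection{Dirichlet twists}
\begin{proof}[Proof of Corollary \ref{C}]
Kato \cite[Thm.~14.2]{K} proved that $L(1,f)\ne0$ implies $\Hf(\BQ,V_f(1))=0$. The converse for CM forms is \cite[Thm.~3.1]{BT}.

If $f$ has no CM, it is not self-contragredient, as its nebentypus is non-trivial. Friedberg--Hoffstein \cite[Thm.~A]{FH} then provide an imaginary quadratic field $K$, with $p$ split, such that $L(1,f\otimes\eta)\ne0$. Kato's theorem for $f\otimes\eta$ gives $\Hf(K,V_f(1))=\Hf(\BQ,V_f(1))$. Now apply Theorem \ref{B} with $\chi=1$.
\end{proof}

\end{document}
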